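\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{them}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\im}{\mathrm i}
\newcommand{\tw}{\mathtt w}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\und}{\underline}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fs}{\mathfrak s}\newcommand{\fd}{\mathfrak d}

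\title{Breakdown of maximal KAM tori for the 1d NLS in low regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the NLS on the circle with a Fourier multiplier, and data with Fourier coefficients of size $\e|j|^{-p}$. In Gevrey regularity most small solutions are known to lie on maximal KAM tori. We prove the opposite in the range $1<p<2$ of weak solutions. If the Taylor coefficients of the nonlinearity do not vanish then, for almost every multiplier, the proportion of data lying on KAM tori tends to zero along $\e=2^{-k}$. We also find the time of the breakdown. A typical solution follows a linear flow up to time $\e^{-\tau(p)+o(1)}$ and no longer, where $\tau(p)\sim24(2-p)^{-2}$ is explicit. The exponent $p=2$ is critical: for $p\ge2$ there is no breakdown in polynomial time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
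\tableofcontents

\section{Introduction}

This paper proves a converse KAM theorem for typical small solutions of a Hamiltonian PDE. The equation is the one studied by Biasco, Massetti and Procesi in \cite{BMP23}:
\begin{equation}\label{NLS}\tag{NLS$_V$}
\im u_t+u_{xx}-V*u+f(|u|^2)u=0,\qquad x\in\R/2\pi\Z .
\end{equation}
The function $f(y)=\sum_{d\ge1}f_dy^d$ is real analytic near $0$, and $(V*u)_j=V_ju_j$ in terms of Fourier coefficients. The multiplier $V$ belongs to $[-1/4,1/4]^\Z$, endowed with the product probability measure $\PP$. For $p>1$ the equation is locally well posed, by variation of constants, in
\[
\tw_p:=\{u:\ |u|_p:=\sup_j\jap j^p|u_j|<\infty\},\qquad \jap j:=\max\{1,|j|\}.
\]
We take initial data in the shell
\[
\cA(p,\e):=\{u:\ a_j/2\le|u_j|\le a_j\ \ \forall j\in\Z\},\qquad a_j:=\e\jap j^{-p}.
\]
If $f=0$, each of these data lies on a maximal invariant torus. A KAM theorem says that such a torus survives, up to a shift of the frequencies and a change of variables close to the identity. We retain only the following consequence.

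\begin{defn}[KAM solutions]
A solution with datum in $\cA(p,\e)$, defined for all $t\ge0$, is \emph{$\delta$-KAM} if there is $\nu\in\R^\Z$ such that
\[
|u_j(t)-u_j(0)e^{-\im\nu_jt}|\le\delta|u_j(0)|\qquad\forall j\in\Z,\ t\ge0 .
\]
\end{defn}

Suppose that a solution is the image of a linear flow on a flat torus, under a map which is $\delta\e/4$-close to the identity in $\tw_p$. Then it is $\delta$-KAM. The map need not be smooth or symplectic, and no condition is put on $\nu$.

\begin{them}\label{main}
Assume that $f_d\ne0$ for all $d\ge1$, and let $1<p<2$. There are $\delta,c>0$ with the following property. Let $\pi_\e$ be any Borel probability measures on $\cA(p,\e)$, endowed with the product topology. Then, for almost every $V$,
\[
\pi_\e\big\{u^0:\ \text{the solution of \eqref{NLS} with datum $u^0$ is $\delta$-KAM}\big\}\le\e^{c}
\]
for all sufficiently small $\e$ of the form $2^{-k}$.
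\end{them}

The theorem applies, for instance, to the saturable nonlinearities $f(y)=\pm y/(1+y)$. It is derived in Section \ref{sec:main} from the quantitative Theorem \ref{break} below. We first recall the context.

\smallskip
\emph{Persistence vs.\ regularity.} Kuksin \cite[Problem 7.1]{K} and Bourgain \cite{B04} asked what happens to full dimensional tori whose actions decay like a power of $|j|$. For \eqref{NLS}, Bourgain \cite{B05} constructed maximal tori with Gevrey decay, see also \cite{BMP21}. Cong \cite{Co} reached the decay $\exp(-c\log^a|j|)$ with $a>2$. In Gevrey spaces the data lying on such tori have asymptotically full measure \cite{BCGP}. Without external parameters, infinite dimensional and full dimensional tori with very fast decay were obtained in \cite{BGR,BP}. Finite regularity was reached in \cite{BMP23}, for every $p>1$, with tori approximately supported on a sparse set of modes. For $p\le2$ these tori carry non classical solutions.

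The authors of \cite{BMP23} ask whether most initial data behave as in finite dimensional KAM theory, and they point out that the answer may depend on the regularity. Theorem \ref{main} shows that it does. The measure statement of \cite{BCGP} has no analogue in $\tw_p$ for $1<p<2$, that is for actions $|j|^{-M}$ with $2<M<4$.

\smallskip
\emph{Comparison with converse KAM results.} In finite dimension, tori are destroyed by perturbations designed for the purpose, see e.g.\ \cite{Ma,CW}. The closest earlier result for PDEs is due to Tong and Li \cite{TL}. For the quintic NLS they construct a Diophantine multiplier with prescribed near resonances on infinitely many blocks of four modes. They show that every orbit then leaves a given neighborhood of a torus with polynomial decay. Their conclusion, an exchange of actions, is stronger than ours, but multipliers with such prescribed resonances form a null set. Here both the multiplier and the datum are typical, and the obstruction is a different one.

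\section{Main results}

\subsection{The critical exponent}\label{heur}
We start with a heuristic count in the spirit of Chirikov \cite{Ch}. There are about $N^{n-3}$ sets of $n$ modes of size $N$ which satisfy $\sum\pm j=\sum\pm j^2=0$. Each contributes to the Hamiltonian a term of size $(\e N^{-p})^n$. Together with the twist produced by the cubic term, it creates a pendulum of width $(\e N^{-p})^{n/2}$. The detuning $\sum\pm V_j$ falls within this width with a comparable probability. The expected number of active pendula is therefore $N^{n-3}(\e N^{-p})^{n/2}$. It reaches $1$ for large $N$ exactly when $n(2-p)>6$, and the inverse of the width then gives a time scale. This leads us to set, for $1<p<2$,
\begin{equation}\label{tau}
\tau(p):=\min\Big\{\frac{n(n-3)}{n(2-p)-6}\ :\ n\ \text{even},\ n(2-p)>6\Big\}.
\end{equation}
We denote by $n(p)\ge8$ a minimizer. One has $\tau(p)>17$, and $\tau(p)\sim24(2-p)^{-2}$ as $p\to2$. For $p$ close to $1$ one has $n(p)=10$.

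\subsection{The breakdown time}
In what follows $\tau:=\tau(p)$ if $1<p<2$, while $\tau\ge17$ is arbitrary if $p\ge2$. We set
\[
w:=\e^\tau,\qquad K:=\lfloor w^{-8}\rfloor,\qquad
\Delta(T):=\inf_{\nu}\ \sup_{0\le t\le T}\ \max_{|j|\le K}\frac{|u_j(t)-u_j(0)e^{-\im\nu_jt}|}{|u_j(0)|},
\]
with $\Delta(T):=\infty$ if the solution does not exist on $[0,T]$.

\begin{them}[Breakdown]\label{break}
Let $1<p<2$, and assume $f_1\ne0$ and $f_{n(p)/2-1}\neq0$. There is $\delta=\delta(p)>0$ such that for every $\eta>0$ there are $c,\e_0>0$ with the following property. For all $\e<\e_0$ and all $u(0)\in\cA(p,\e)$, one has
\[
\Delta(\e^{-\tau-\eta})>\delta
\]
for all $V$ outside a set of measure at most $\e^c$.
\end{them}

\begin{them}[Linear motion before the breakdown]\label{stab}
Let $p>1$ and let $f$ be arbitrary. For every $\eta>0$ there are $c,\e_0>0$ with the following property. For all $\e<\e_0$ and all $u(0)\in\cA(p,\e)$, one has
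\[
\Delta(\e^{-\tau+\eta})\le\e^c,\qquad \big||u_j(t)|-|u_j(0)|\big|\le\e^c|u_j(0)|\quad\forall j\in\Z,\ 0\le t\le\e^{-\tau+\eta},
\]
for all $V$ outside a set of measure at most $\e^c$.
\end{them}

Thus the exponent \eqref{tau} is exact. Since $\tau$ is arbitrary for $p\geq2$, Theorem \ref{break} fails in that range for every polynomial time scale.

\begin{rmk}
The tori that we exclude are the primary ones, namely small deformations of the linear motion. We do not prove that typical solutions fail to be almost periodic: they could lie on secondary tori, such as those studied in finite dimension in \cite{BC}. For $p\ge2$ we make no claim on infinite times. The hypothesis of Theorem \ref{break} excludes pure power nonlinearities.
\end{rmk}

\subsection{Plan of the paper, strategy and main novelties}
We must isolate one pendulum of size $w^2$ in a Hamiltonian whose nonlinear part has size $\e^4$. All the larger terms have to be removed, down to the scale at which perturbation theory stops converging. For this reason we cannot afford the loss of any fixed power of $\e$.

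In Section \ref{sec:bnf} a Birkhoff normal form in the style of \cite{BG,FG} leaves only the terms that are almost resonant for the frequencies $j^2$. In Section \ref{sec:iter} we reveal $V$ with increasing precision $\rho$. At each step we remove the terms whose divisor has become much larger than $\rho$. The Hamiltonian is expanded around the actions of the datum, as in \cite{B05,BMP21}, see also \cite{BFG,BCa}.

No Diophantine condition is imposed. We show instead that a sum of fractional powers of the sizes of the remaining terms decreases like $\rho$. The use of fractional powers is inspired by \cite{AM}. The new point is that every term carries its own exponent, in such a way that the estimates are both stable under Poisson brackets (Section \ref{sec:fun}) and sharp (Lemma \ref{expo}).

In Section \ref{sec:meas} a second moment argument produces a resonance among $n(p)$ modes, on which the other terms have a negligible effect. In Section \ref{sec:end} we show that its resonant angle obeys the pendulum equation.

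\section{Proof of Theorem \ref{main}}\label{sec:main}

Take $\delta\le1/2$ and $c$ from Theorem \ref{break}, with $\eta=1$. Let $\mathcal K_\e$ be the set of pairs $(V,u^0)$, with $u^0\in\cA(p,\e)$, which generate a $\delta$-KAM solution.

This set is closed in the product topology. Indeed, along a convergent sequence of such pairs the solutions satisfy $|u_j|\le2a_j$. For each $j$, the derivatives $\dot u_j$ are then bounded, and hence so are the frequencies $\nu_j$. A subsequence converges in $\ell^1$, locally uniformly in time, to a $\delta$-KAM solution.

By Theorem \ref{break} and Fubini's theorem, $(\PP\otimes\pi_\e)(\mathcal K_\e)\le\e^c$. So the set of $V$ whose section has $\pi_\e$-measure larger than $\e^{c/2}$ has probability at most $\e^{c/2}$. The Borel--Cantelli lemma concludes the proof, after renaming $c$. \qed

\section{Functional setting}\label{sec:fun}

We fix the datum $u^0\in\cA(p,\e)$. Constants implied by $\lesssim$ and $O(\cdot)$ do not depend on $\e,u^0,V$, and $\e$ is always small. They may depend on the degrees of the polynomials involved, which will be bounded independently of $\e$.

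The mass $\|u\|^2=\sum|u_j|^2$ is conserved. Multiplying $u$ by $e^{-2\im f_1\|u\|^2t}$ does not change $\Delta(T)$, and turns the equation into $\dot u_j=-\im\partial_{\bar u_j}H$, with
\[
H=\sum_j(j^2+V_j)|u_j|^2-\frac1{2\pi}\int_0^{2\pi}\sum_{d\geq1}\frac{f_d}{d+1}|u|^{2d+2}\,dx+f_1\|u\|^4 .
\]
We write $u_j=\sqrt{I_j}e^{-\im\theta_j}$. Then $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$ and $\{F,G\}=\partial_\theta F\cdot\partial_IG-\partial_IF\cdot\partial_\theta G$.

\begin{defn}[Terms and lists]
A \emph{harmonic} is a finitely supported $\ell\in\Z^\Z$ with $\sum\ell_j=\sum j\ell_j=0$. We set
\[
|\ell|=\sum|\ell_j|,\qquad \cE(\ell)=\sum j^2\ell_j,\qquad u^\ell=\prod u_j^{\ell_j^+}\bar u_j^{\ell_j^-}.
\]
The \emph{legs} of $\ell$ are the indices $j$, each repeated $|\ell_j|$ times, ordered so that $|j_1|\ge|j_2|\ge\dots$.

A \emph{term} is a function $g=u^\ell\varphi(I)$, where $\varphi$ is a polynomial with coefficients holomorphic in $V$. A \emph{list} is a finite family of terms, and we denote its sum by the same letter. The bracket of two terms is a term, so the brackets of all pairs from two lists form a list.
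\end{defn}

In the rest of this section only the modes $|j|\le K$ are present, and $m$ is an integer which tends to infinity as $\e\to0$.

\subsection{Norms}
A \emph{frame} consists of a radius $\rho\in[w,1]$, a complex polydisc $\cP$ of multipliers, and a center $I^c(V)$, holomorphic on $\cP$, with $|I^c_j-|u_j^0|^2|\le a_j^2/100$. Given a frame we set
\[
J:=I-I^c,\qquad R_j:=\min\{\rho,a_j^2\},\qquad \|(\theta',I')\|_\rho:=|\theta'|_\infty+\sum_j|I'_j|/R_j ,
\]
and we define the complex domains
\[
\cD(d):=\Big\{|\mathrm{Im}\,\theta_j|<d,\quad |J_j|<dR_j,\quad \sum_j|J_j|/R_j<dm\Big\},\qquad d\le 1/10 .
\]
The \emph{majorant} of $g=u^\ell\sum_\gamma c_\gamma(V)J^\gamma$ is
\[
\und g(x,y):=\prod_jx_j^{|\ell_j|}\sum_\gamma\sup_{\cP}|c_\gamma|\,y^\gamma .
\]
The majorant of a list is the sum of the majorants of its terms. Below, $\xi$ ranges over the indicator functions of the sets of at most $m$ modes.

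For $\alpha\ge0$ let $b^\alpha_j:=\max\{a_j,\alpha\}$ and $R_j^\alpha:=\min\{\rho,(b_j^\alpha)^2\}$. We define
\[
W_\alpha(g):=\max_\xi\und g(b^\alpha,R^\alpha\xi),\qquad
\cN(F):=\max_\xi\big[(1+\sqrt\rho\,\fd)\und F\big](a+\sqrt\rho\,\xi,\rho\xi),\qquad \fd:=\sum_j\partial_{x_j}.
\]
Expand the last expression in powers of $\sqrt\rho$. The powers $\le3$ define $\cN^{\rm lo}$, and the powers $\ge4$ define $\cN^{\rm hi}$. The norm $W_\alpha$ will be used to count terms, while $\cN$ will control the dependence of the frequencies on the actions.

Each term of our lists carries a \emph{label} $(\alpha,q)$, with $0<\alpha\le\e$ and $q_0\le q\le1$. Here $q_0>1/2$ will be fixed in Lemma \ref{expo}. The bracket of two terms is labelled by the smaller $\alpha$ and the larger $q$. We write
\[
W(g):=W_\alpha(g),\qquad \fs(g):=\frac{W(g)}{\rho\min\{\rho,\alpha^2\}} .
\]
The following lemma is proved in the Appendix.

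\begin{lemma}\label{norms}
Let $g,g'$ be terms with labels $(\alpha,q)$, $(\alpha',q')$, and let $\ell$ be the harmonic of $g$.
\begin{enumerate}
\item[(i)] If $\alpha\le\alpha'$ then $W(\{g,g'\})\lesssim\rho\,W(g)\,\fs(g')$.
\item[(ii)] For any two lists, $\cN(\{F,G\})\lesssim\rho^{-1}\cN(F)\cN(G)$.
\item[(iii)] $\cN^{\rm lo}(g)\lesssim\rho^2\fs(g)+\rho^{3/2}\alpha^{-3}W(g)$.
\item[(iv)] On $\cD(1/10)$ one has $|g|\lesssim\min\{W(g),\cN(g)\}$, $|\partial_{I_j}g|\lesssim\rho\,\fs(g)$ and $|\partial_{\theta_j}g|\lesssim|\ell_j|R_j\rho\,\fs(g)$. In particular the Hamiltonian vector field of $g$ satisfies $\|X_g\|_\rho\lesssim\rho\,\fs(g)$.
\item[(v)] Shrinking $\rho$ and $\cP$ does not increase $W$ or $\rho^{-2}\cN^{\rm hi}$. Moving the center by $h(V)$, with $\sum_j\sup_\cP|h_j|/R_j\le1$, multiplies $W$ and $\cN$ by at most a constant.
\item[(vi)] For $0\le y_j\lesssim\rho$ with $\sum y_j\lesssim m\rho$, and any set $\cJ$ of at most $m$ modes,
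\[
\sum_{j\in\cJ}\partial_{y_j}\und F(a,y)\lesssim\cN(F)/\rho,\qquad \partial_{y_j}\partial_{y_k}\und F(a,y)\lesssim\cN(F)/\rho^2 .
\]
\end{enumerate}
\end{lemma}

\subsection{The weight of a list}
Let $c_*\in(0,1)$ be the constant of Lemma \ref{expo}. The \emph{weight} of a list is $\mu(F):=\sum_{g\in F}\mu(g)$, where
\[
\mu(g):=\e^{-c_*}\Big(\frac{W(g)}{\alpha^2}\Big)^q+\e^{-c_*}\frac{W(g)}{\alpha^3}+w\Big(\frac{W(g)}{w^2}\Big)^q .
\]
Set
\[
\Gamma=\Gamma(\rho):=\e^{c_*}\rho^{-1}+w^{2q_0-1}\rho^{-2q_0}.
\]
Since $w\le\rho\le1$ and $q_0\le q\le1$, we have $\fs(g)^q\le\Gamma\mu(g)$. Together with Lemma \ref{norms}(iii), this shows that
\begin{equation}\label{small}
\Gamma\mu(F)\le1\quad\Longrightarrow\quad \sum_{g\in F}\fs(g)\le\Gamma\mu(F),\qquad\cN^{\rm lo}(F)\lesssim\rho^2\,\Gamma\mu(F).
\end{equation}

\begin{lemma}[Algebra property]\label{alg}
If $\Gamma\mu(F)\le1$ and $\Gamma\mu(G)\le1$, then $\mu(\rho^{-1}\{F,G\})\lesssim\Gamma\mu(F)\mu(G)$.
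\end{lemma}

\begin{proof}
Take a term from each list, and call them $g,g'$ so that $\alpha\le\alpha'$. Put $h=\rho^{-1}\{g,g'\}$. By Lemma \ref{norms}(i) and the definition of $\fs$,
\[
W(h)\lesssim W(g)\fs(g')\le W(g')\fs(g).
\]
The numbers $\fs(g)$, $\fs(g')$ and $W(g)/\alpha^2$ are at most $1$, and the exponent of $h$ is $\max\{q,q'\}$. Hence the first two summands of $\mu(h)$ are $\lesssim\mu(g)\fs(g')^{q'}$. If $q\ge q'$ the same holds for the third summand. If $q<q'$, the third summand is $\lesssim\mu(g')\fs(g)^q$. In all cases $\mu(h)\lesssim\Gamma\mu(g)\mu(g')$.
\end{proof}

\section{Birkhoff normal form and counting of resonances}\label{sec:bnf}

\begin{lemma}\label{triple}
Let $\zeta>0$, and fix three signs and two integers $A,B$. Consider the integer solutions of
\[
\pm x\pm y\pm z=A,\qquad \pm x^2\pm y^2\pm z^2=B
\]
in which unknowns with opposite signs are distinct. There are $\lesssim(1+A^2+|B|)^\zeta$ of them, and they all have size $\lesssim1+A^2+|B|$.
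\end{lemma}

\begin{proof}
For the signs $(+,+,-)$ one has $2(x-z)(y-z)=A^2-B\ne0$. For the signs $(+,+,+)$ one has $2(X^2+XY+Y^2)=9B-3A^2$, where $X=3x-A$ and $Y=3y-A$. The divisor bound applies in both cases.
\end{proof}

Fix an even $D\ge12\tau$. Let $\cL$ be the set of harmonics with $6\le|\ell|\le D$ and $|\cE(\ell)|<|\ell|/2$. By Lemma \ref{triple}, an element of $\cL$ satisfies $|j_1|\lesssim\jap{j_4}^2$. Moreover it is determined by its legs $j_4,j_5,\dots$ up to $O(\jap{j_4}^\zeta)$ choices.

The next statement is standard, except for its last sentence. The proof is in the Appendix.

\begin{prop}\label{bnf}
Let $H^M$ be the restriction of $H$ to the modes $|j|\le M$, and let $V$ be complex with $|V_j|\le3/8$. There is a symplectic map $\cB$ on a small ball of $\tw_p$, holomorphic in $(u,\bar u,V)$ and real for real $V$, such that
\[
H^M\circ\cB=\sum_j(j^2+V_j)I_j+\frac{f_1}2\sum_jI_j^2+Z_*(I)+\sum_{\ell\in\cL}u^\ell\varphi_\ell(I)+\mathcal R .
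\]
The polynomials $Z_*$ and $\varphi_\ell$ have bounded degree and bounded coefficients, and $Z_*$ vanishes to third order at $I=0$. Moreover
\[
|\cB^{\pm1}(u)-u|_p\lesssim|u|_p^3,\qquad |X_{\mathcal R}(u)|_p\lesssim|u|_p^{D+1},
\]
and the differentials of $\cB^{\pm1}$ are bounded on $\ell^1$. All bounds are uniform in $M$ and $V$.

Finally, let $\ell\in\cL$ have $n$ distinct legs. Assume that
\begin{equation}\label{generic}
\Big|\sum_{j\in\cJ}\ell_jj^2-\Big(\sum_{j\in\cJ}\ell_j\Big)\Big(\sum_{j\in\cJ}\ell_jj\Big)^2\Big|\ge\Lambda
\end{equation}
for all sets $\cJ$ of legs with $3\le\#\cJ\le n-3$ and $\sum_{\cJ}\ell_j=\pm1$. Then $\varphi_\ell(0)=c_n+O(1/\Lambda)$, where $c_n:=-\frac2n((n/2)!)^2f_{n/2-1}$.
\end{prop}

Fix $M\ge K$ such that $M^{1-p}K^{1+p}\le\e w^4$. Let $H_0$ be the restriction of $H^M\circ\cB-\mathcal R$ to the modes $|j|\le K$. Let $z^0(t)$ be the action-angle coordinates of the modes $|j|\le K$ of $v(t):=\cB^{-1}(\Pi_Mu(t))$, where $\Pi_M$ is the Fourier truncation. The point $z^0(0)$ is holomorphic in $V$. From now on only the coordinates $V_j$ with $|j|\le M$ play a role.

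\begin{lemma}[Reduction to finite dimension]\label{red}
Let $V$ be real and $t\le\e^{-\tau-1}$. As long as $a_j/4\le|u_j(t)|\le2a_j$ for all $|j|\le K$, the solution exists and
\[
\big||u_j(t)|-|u_j(0)|\big|\lesssim\e^2a_j\quad\text{for }|j|>K,\qquad\quad \|\dot z^0-X_{H_0}(z^0)\|_1\lesssim w^4 .
\]
Here $\|\cdot\|_1$ is the norm $\|\cdot\|_\rho$ with $\rho=1$.
\end{lemma}

\begin{proof}
Work on an interval where $|u(t)|_p\le3\e$. The curve $\Pi_Mu$ solves the equation of $H^M$ up to an error $O(M^{1-p})$ in $\ell^1$. So $v$ solves the equation of $H^M\circ\cB-\mathcal R$ up to an error $O(M^{1-p}+\e^Da_j)$ on the mode $j$.

For $\ell\in\cL$ put $Y_\ell:=\prod_{i\ge3}a_{j_i}$. Then $|v^\ell|\lesssim a_j^2Y_\ell$ for every leg $j$, because $|j_2|\gtrsim|j_1|$. The counting above, with $\zeta=p-1$, and the bound $a_{j_3}\jap{j_4}^{p-1}\le\jap{j_4}^{-1}\lesssim\jap{j_1}^{-1/2}$ give
\begin{equation}\label{tail}
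\sum_{\ell\in\cL}Y_\ell\lesssim1,\qquad \sum_{\ell\in\cL,\ |j_1|>K}Y_\ell\lesssim K^{-1/2}\lesssim w^4 .
\end{equation}
Thus $|\frac d{dt}|v_j|^2|\lesssim w^4a_j^2+M^{1-p}a_j$ for $|j|>K$. This holds for every truncation parameter $M\ge|j|$, and so does $|v_j-u_j|\lesssim\e^2a_j$. Integrating in time and letting $M\to\infty$, we get the first estimate. By continuity, it keeps $|u(t)|_p$ below $3\e$.

For the second estimate we return to the fixed value of $M$. The terms with $|j_1|>K$ contribute $O(w^4)$, by \eqref{tail}. Setting $I_j=0$ for $|j|>K$ changes $\varphi_\ell$, $\nabla\varphi_\ell$ and $\nabla Z_*$ by $O(1/K)$, and we use \eqref{tail} again. The remaining error is $\lesssim K(\e^D+M^{1-p}/a_K)\lesssim w^4$.
\end{proof}

The next lemma is the place where the value \eqref{tau} enters. It is proved in the Appendix.

\begin{lemma}[Choice of the exponents]\label{expo}
There are $q_0\in(1/2,1)$ and $c_*\in(0,1)$, depending only on $p$ and $\tau$, with the following property. For every even $n\in[6,D]$ and every $L\ge1$ there is $q=q(n,L)\in[q_0,1]$ such that, setting $\alpha=\e L^{-p}$ and $\Sigma=\sum_{\jap j\le2L}a_j^q$,
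\[
\alpha^q\Sigma^{n-3}\lesssim\e^{c_*}\log^n(2L),\qquad w^{1-2q}\alpha^{3q}\Sigma^{n-3}\lesssim\log^n(2L).
\]
\end{lemma}

Let $F_0$ be the list of the terms $g_\ell=u^\ell\varphi_\ell$, $\ell\in\cL$, of $H_0$. Given $\ell$, let $L$ be the power of $2$ with $L\le\jap{j_3}<2L$. We give $g_\ell$ the label $(\e L^{-p},q(|\ell|,L))$.

In a frame with $m\rho\le1$ one has $W(g_\ell)\lesssim\alpha^3\prod_{i\ge4}a_{j_i}$. Summing over the $\ell$ with given $|\ell|=n$ and given $L$, we find
\[
\sum W(g_\ell)^q\lesssim K^\zeta\alpha^{3q}\Sigma^{n-3},\qquad \sum W(g_\ell)\alpha^{-3}\lesssim K^\zeta\e^3 .
\]
There are $O(\log K)$ pairs $(n,L)$ and $\zeta>0$ is arbitrary. Lemma \ref{expo} then gives, for every fixed $\sigma>0$,
\begin{equation}\label{mu0}
\mu(F_0)\le\e^{-\sigma}.
\end{equation}

\section{Iterative Lemma}\label{sec:iter}

\subsection{Parameters}
We set
\[
\beta:=\tfrac1{100}\min\{\eta,c_*,2q_0-1\},\qquad \kappa:=\beta(2q_0-1)/20,\qquad m:=\lceil\e^{-2\beta}\rceil .
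\]
Let $\rho_0=1/2$. For $s\ge1$ let $\rho_s$ be a power of $2$ comparable to $\e^{20\beta+(s-1)\kappa}$. Let $S$ be the last index with $20\beta+(s-1)\kappa\le\tau-\beta$, and let $S'$ be the first one with $20\beta+(s-1)\kappa\ge\tau+\kappa$. Both are independent of $\e$. Finally set
\[
\sigma:=\frac{\kappa}{100DS'},\qquad\lambda_s:=\e^{-\sigma}\rho_s,\qquad B:=\rho_S/w,
\]
so that $\e^{-\beta}\lesssim B\lesssim\e^{-\beta-\kappa}$. We have
\begin{equation}\label{gam}
\Gamma(\rho_s)\rho_{s-1}^2\lesssim\e^{15\kappa}\rho_s,\qquad1\le s\le S .
\end{equation}
For $s\ge2$ this follows from $\rho_s\Gamma(\rho_s)=\e^{c_*}+(w/\rho_s)^{2q_0-1}\lesssim\e^{20\kappa}$. For $s=1$ it follows from the choice of $\beta$.

Partition $[-1/4,1/4]^{2M+1}$ into cubes of side $\rho_s$, which we call \emph{cells}. Let $\cF_s$ be the $\sigma$-algebra that they generate. Let $V^s$ be the center of the cell containing $V$, and let $\cP_s$ be the complex polydisc with center $V^s$ and radius $3\rho_s/4$. Fix $Q$ such that $K\e^Qa_K^{-2}\le w^4$, and put $d_s:=(2S-s)/(20S)$.

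\subsection{The normal form}

\begin{lemma}[Iterative Lemma]\label{iter}
There are events $\cG_0\supset\cG_1\supset\dots\supset\cG_S$, with $\cG_s\in\cF_s$ and $\PP(\cG_s)\ge1-O(\e^\sigma)$, such that the following holds on each cell of $\cG_s$.

There is a symplectic map $\Psi_s=\Phi_1\circ\dots\circ\Phi_s$, holomorphic in $V\in\cP_s$ and real for real $V$. Let $I^s(V)$ be the actions of the point $\Psi_s^{-1}(z^0(0))$. Use the frame $(\rho,\cP_s,I^s)$, where $\rho=\rho_{\max\{s,1\}}$. Then, on $\cD(d_s)$,
\[
H_0\circ\Psi_s=\mathrm{const}+\omega_s\cdot J+\frac{f_1}2\sum_jJ_j^2+\tilde Z_s+F_s+O(\e^Q).
\]
Here $\tilde Z_s$ is a polynomial in $J$ which vanishes to second order at $0$. The list $F_s=F^{\rm or}_s\cup F_s^{\rm sec}$ consists of terms with non zero harmonics. Moreover:
\begin{enumerate}
\item[(a)] $F_s^{\rm or}$ consists of the $g_\ell\in F_0$ with $|\bar\omega_r\cdot\ell|\le\lambda_r$ for $1\le r\le s$, where $\bar\omega_r:=\omega_{r-1}(V^r)$;
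\item[(b)] $\mu(F_s^{\rm or})\le\e^{-3\sigma(s+1)}\rho_s$ and $\mu(F_s^{\rm sec})\le\e^{12\kappa-3\sigma s}\rho_s$;
\item[(c)] $\cN(F_s)+\cN(\tilde Z_s)\lesssim\e^{10\kappa}\rho^2$;
\item[(d)] $\omega_{0,j}=j^2+V_j+O(\e^2)$, and for $s\ge1$ one has $|\omega_s-\omega_{s-1}|_\infty\lesssim\e^{10\kappa}\rho_s$ and $\|\Phi_s^{\pm1}-\mathrm{Id}\|_{\rho_s}\lesssim\e^{10\kappa}$.
\end{enumerate}
\end{lemma}

Before the proof we record a consequence of (d). By Cauchy estimates, $\omega_s(V)-V$ is Lipschitz in $\ell^\infty$, with constant $O(\e^{10\kappa})$, on the polydisc of center $V^s$ and radius $2\rho_s/3$. Put
\[
\Lambda_0:=0,\qquad\Lambda_{s,j}:=\bar\omega_{s,j}-j^2-V^s_j,\qquad X_{s,j}:=j^2+V_j+\Lambda_{s,j}.
\]
The vector $\Lambda_s$ is defined on $\cG_{s-1}$. It is $\cF_s$-measurable, and
\begin{equation}\label{shift}
|\Lambda_s-\Lambda_{s-1}|_\infty\lesssim\e^{9\kappa}\rho_s .
\end{equation}
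Outside $\cG_{s-1}$ we set $\Lambda_s:=\Lambda_{s-1}$. For $S<s\le S'$ we use the same definitions with $\bar\omega_s:=\omega_S(V^s)$ and $\cG_{s-1}:=\cG_S$. Then \eqref{shift} holds everywhere, for all $s\le S'$.

\begin{proof}[Proof of Lemma \ref{iter}]
\emph{Initial step.} We take $\Psi_0=\mathrm{Id}$ and $F^{\rm or}_0=F_0$. Then (b) is \eqref{mu0} and (d) is clear. The bound on $\cN^{\rm lo}$ follows from \eqref{small} and \eqref{gam}.

All the monomials of $F_0$ and $Z_*$ have degree at least $6$ in $(u,\bar u)$ and bounded coefficients. By momentum conservation, a leg is determined by the other ones. Hence the part of $\cN$ of order $r$ in $\sqrt{\rho_1}$ is $\lesssim\e^{\max\{6-r,0\}}(m\sqrt{\rho_1})^r$. For $r\ge4$ this is $\lesssim\e^{8\beta}\rho_1^2$, which gives (c).

Assume now that the statement holds for $s-1$, and fix a cell of $\cG_{s-1}$.

\emph{First step (selection of the cell).} Call a term of $F_{s-1}$ \emph{resonant} if its harmonic satisfies $|\bar\omega_s\cdot\ell|\le\lambda_s$. By \eqref{shift} this implies $|X_{s-1}\cdot\ell|\le2\lambda_s$. Given $\cF_{s-1}$, the variable $X_{s-1}\cdot\ell$ has a density $\lesssim1/\rho_{s-1}$. So each term is resonant with conditional probability $\lesssim\lambda_s/\rho_{s-1}$, while its weight is $\cF_{s-1}$-measurable.

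We define $\cG_s$ by requiring that, in each of the lists $F^{\rm or}_{s-1}$ and $F_{s-1}^{\rm sec}$, the resonant terms carry at most a fraction $\e^{-2\sigma}\rho_s/\rho_{s-1}$ of the weight. By Markov's inequality, $\PP(\cG_{s-1}\setminus\cG_s)\lesssim\e^\sigma$.

Fix a cell of $\cG_s$ and pass to the frame $(\rho,\cP_s,I^{s-1})$, with $\rho=\rho_s$. Write $F_{s-1}=F=F^{\rm res}\cup F^{\rm non}$, and let $Z$ be the integrable part of the Hamiltonian. By Lemma \ref{norms}(v), (b), (c), \eqref{small} and \eqref{gam},
\begin{equation}\label{pre}
\Gamma\mu(F)\lesssim\e^{14\kappa},\qquad\Gamma\mu(F)^2\lesssim\e^{14\kappa}\rho,\qquad\cN(F)+\cN(\tilde Z_{s-1})\lesssim\e^{10\kappa}\rho^2 .
\end{equation}

\emph{Second step (homological equation).} For a non resonant harmonic write $\ell\cdot\nabla Z=(\bar\omega_s\cdot\ell)(1+\chi_\ell)$. On $\cP_s$ we have $|\omega_{s-1}-\bar\omega_s|_\infty\lesssim\rho$. By Lemma \ref{norms}(vi), the majorant of the polynomial $\chi_\ell$ at $y=\rho\xi$ is then $\lesssim\rho/\lambda_s=\e^\sigma$. Take $h_0:=\lceil Q/\sigma\rceil$ and define
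\[
G:=\sum_{g\in F^{\rm non}}\frac{\im\,g}{\bar\omega_s\cdot\ell}\sum_{h<h_0}(-\chi_\ell)^h ,
\]
where each term keeps its label. For real $V$ the function $G$ is real. Since $\{Z,g\}=\im(\ell\cdot\nabla Z)g$, we get
\[
\{Z,G\}=-F^{\rm non}+E,\qquad\cN(E)\lesssim\e^Q,\qquad\mu(\rho G)\lesssim\mu(F),\qquad\cN(\rho G)\lesssim\cN(F).
\]

\emph{Third step (the new Hamiltonian).} By Lemma \ref{norms}(iv), \eqref{small} and \eqref{pre}, one has $\|X_G\|_\rho\lesssim\e^{14\kappa}$. So the flow $\Phi^t$ of $G$ is defined for $|t|\le1$ on every $\cD(d)$ with fixed $d<d_{s-1}$, and it is $O(\e^{14\kappa})$-close to the identity. Let $\Phi_s:=\Phi^1$ and $\mathrm{ad}:=\{\cdot,G\}$. Then
\[
(Z+F)\circ\Phi_s=Z+F\circ\Phi_s+\int_0^1(E-F^{\rm non})\circ\Phi^t\,dt=Z+F^{\rm res}+F^{\rm new}+O(\e^Q),
\]
where
\[
F^{\rm new}:=\sum_{h=1}^{h_0}\mathrm{ad}^h\Big(\frac F{h!}-\frac{F^{\rm non}}{(h+1)!}\Big).
\]
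The Taylor remainder is bounded by Lemma \ref{norms}(ii) and (iv), since each bracket with $G$ gains a factor $\e^{10\kappa}$. By Lemma \ref{alg}, Lemma \ref{norms}(ii) and \eqref{pre},
\[
\mu(F^{\rm new})\lesssim\Gamma\mu(F)^2\lesssim\e^{14\kappa}\rho,\qquad\cN(F^{\rm new})\lesssim\e^{10\kappa}\rho^2 .
\]
The terms of $F^{\rm new}$ with zero harmonic are added to $Z$. The other ones, together with the resonant terms of $F_{s-1}^{\rm sec}$, form $F_s^{\rm sec}$.

\emph{Fourth step (the new center).} Applying Lemma \ref{norms}(iv) to each term of $G$, we get
\[
\sum_j\sup_{\cP_s}|I^s_j-I^{s-1}_j|/R_j\lesssim\e^{14\kappa}.
\]
By Lemma \ref{norms}(v), passing to the center $I^s$ changes all the norms by at most a constant factor. This proves (c). It also proves (b), since the constants are absorbed by a factor $\e^{-\sigma}$. The bound on $\omega_s-\omega_{s-1}$ follows from Lemma \ref{norms}(vi). The number of steps and $h_0$ are independent of $\e$, so all the degrees remain bounded.
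\end{proof}

\subsection{The equations in the final variables}
From now on we use the final frame, and we write $\rho=\rho_S$, $\omega=\omega_S$, $F=F_S$, $\tilde Z=\tilde Z_S$. By (b), \eqref{small} and \eqref{gam},
\begin{equation}\label{fin}
\sum_{g\in F}\fs(g)\lesssim\e^{14\kappa},\qquad\mu(F^{\rm sec}_S)\le\e^{11\kappa}\rho .
\end{equation}
Let $F[j]$ be the set of the terms of $F$ that have $j$ among their legs.

Let $V\in\cG_S$ be real and $t\le\e^{-\tau-1}$. We define the curve $z(t)=(\theta(t),I(t))=\Psi_S^{-1}(z^0(t))$ by continuity, starting from $J(0)=0$. As long as $z(t)\in\cD(1/40)$ we have, by (d) and Proposition \ref{bnf},
\begin{equation}\label{close}
|u_j(t)-\sqrt{I_j(t)}e^{-\im\theta_j(t)}|\lesssim\e^{10\kappa}a_j,\qquad|j|\le K .
\end{equation}
Thus the hypothesis of Lemma \ref{red} holds with room to spare. The solution and the curve $z$ can therefore be continued until $z$ reaches the boundary of $\cD(1/40)$.

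By Cauchy estimates, $d\Phi_s^{-1}$ is bounded for the norm $\|\cdot\|_{\rho_s}$. So $d\Psi_S^{-1}$ has norm $\lesssim1/\rho$ from $\|\cdot\|_1$ to $\|\cdot\|_\rho$. Also by Cauchy estimates, the remainder $O(\e^Q)$ has a vector field of norm $\lesssim w^4$. Hence
\begin{equation}\label{eq}
\dot\theta_j=\omega_j+f_1J_j+\partial_{I_j}(\tilde Z+F)+O(w^3),\qquad\dot J_j=-\partial_{\theta_j}F+R_je_j(t),\qquad\sum_j|e_j|\lesssim w^3 .
\end{equation}
In particular, by Lemma \ref{norms}(iv), (vi) and \eqref{fin},
\begin{equation}\label{rough}
\dot\theta_j=\omega_j+f_1J_j+O(\e^{10\kappa}\rho),\qquad\frac{|\dot J_j|}{R_j}\lesssim\rho\sum_{g\in F[j]}\fs(g)+|e_j|,\qquad\sum_j\frac{|\dot J_j|}{R_j}\lesssim\e^{14\kappa}\rho .
\end{equation}

\section{Measure estimates}\label{sec:meas}

In this section we assume the hypotheses of Theorem \ref{break}, and $n=n(p)$. Let
\[
N:=\lceil\e^{-\tau/(n-3)-\sigma}\rceil,\qquad\varpi:=(\e N^{-p})^{n/2}.
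\]
By \eqref{tau},
\begin{equation}\label{scales}
N\ge\e^{-1},\qquad\varpi\asymp\e^{\sigma pn/2}w,\qquad N^{n-3}\varpi\asymp\e^{-\sigma(n(2-p)-6)/2}.
\end{equation}
The last quantity is a negative power of $\e$. Note also that $\e^\kappa w=o(\varpi)$ and $\e^\kappa w^2=o(\varpi^2)$.

\subsection{Targets}
A \emph{target} is a harmonic $\ell$ with $n$ distinct legs in $[N,2N]$, with $\cE(\ell)=0$, which satisfies \eqref{generic} with $\Lambda=\sqrt N$. Let $\cT\subset\cL$ be the set of targets.

\begin{lemma}\label{targets}
One has $\#\cT\gtrsim N^{n-3}$, and each mode is a leg of $\lesssim\e^{-\sigma}N^{n-4}$ targets.
\end{lemma}

\begin{proof}
The second claim follows from Lemma \ref{triple}. By the Cauchy--Schwarz inequality, there are $\gtrsim N^{n-3}$ pairs of $(n/2)$-tuples in $[N,2N]$ with the same sum and the same sum of squares. We discard two kinds of pairs.

First we discard the pairs with a repeated entry. Let $\Theta(x,t)=\sum_{N\le j\le2N}e^{\im(jx+j^2t)}$. One has $\int_{[0,2\pi]^2}|\Theta|^6\lesssim N^{3+\zeta}$ for every $\zeta>0$, see \cite{B93}. Fixing the repeated value and using $n-2\ge6$, we see that the number of these pairs is $\lesssim N\int|\Theta|^{n-2}\lesssim N^{n-4+\zeta}$.

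Next we discard the pairs which violate \eqref{generic} for some $\cJ$. Fix the value of $\sum_\cJ\ell_jj$ and that of the expression in \eqref{generic}. Fix also all but three of the entries in $\cJ$, and all but three of those outside $\cJ$. Lemma \ref{triple} applies to the two remaining triples. So there are $\lesssim N\cdot N^{1/2}\cdot N^{n-6+\zeta}$ such pairs.
\end{proof}

For $\ell\in\cT$ we set
\[
\varpi_\ell:=\Big(2n|f_1c_n|\prod_{\ell_j\ne0}|u_j^0|\Big)^{1/2}\asymp\varpi,\qquad U_\ell:=[\varpi_\ell/2,\varpi_\ell].
\]
We say that $\ell$ is \emph{selected} if $X_{S'}\cdot\ell\in U_\ell$.

\begin{lemma}\label{prob}
Let $\ell,\ell'$ be linearly independent harmonics of bounded degree. Let $r\le s\le S'$, and let $U,U'$ be intervals of length at most $\lambda$, with $\lambda\ge\rho_s$. Then
\[
\PP(X_s\cdot\ell\in U\,|\,\cF_r)\lesssim\lambda/\rho_r,\qquad\PP(X_s\cdot\ell\in U,\ X_s\cdot\ell'\in U')\lesssim\lambda^2 .
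\]
Moreover, outside a set of measure $O(\e^c)$ with $c>0$, at least one target is selected.
\end{lemma}

\begin{proof}
Let $r<k\le s$. By \eqref{shift}, the event $X_s\cdot\ell\in U$ implies that $(X_{k-1}-V+V^k)\cdot\ell$ is within $O(\rho_k)$ of $U$. This last event belongs to $\cF_k$. Given $\cF_{k-1}$, its probability is $\lesssim\min\{1,(\lambda+\rho_k)/\rho_{k-1}\}$. Multiplying over $k$ we get the first bound. The second one is proved in the same way, since $(V\cdot\ell,V\cdot\ell')$ has a density $\lesssim\rho_{k-1}^{-2}$ given $\cF_{k-1}$.

For $\ell\in\cT$ let $P_\ell:=\PP(V\cdot\ell\in U_\ell)\asymp\varpi$. Note that $X_0\cdot\ell=V\cdot\ell$. We pass from $X_0$ to $X_{S'}$ one step at a time, as in Lindeberg's method.

Given $\cF_s$, the variables $X_s\cdot\ell$ and $X_{s-1}\cdot\ell$ are translates of $(V-V^s)\cdot\ell$, by constants which differ by $O(\e^{9\kappa}\rho_s)$. The density of $(V-V^s)\cdot\ell$ is $\lesssim\rho_s^{-1}$, has Lipschitz constant $\lesssim\rho_s^{-2}$, and is supported in an interval of length $O(\rho_s)$. So the two conditional probabilities of falling in $U_\ell$ are $\lesssim\min\{1,\varpi/\rho_s\}$, and they differ by $\lesssim\e^{9\kappa}\min\{1,\varpi/\rho_s\}$. Both vanish unless $X_s\cdot\ell$ is within $O(\rho_s)$ of $U_\ell$, which has probability $\lesssim\varpi+\rho_s$. Summing over $s$,
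\[
\PP(\ell\text{ is selected})=P_\ell(1+O(\e^{9\kappa})).
\]
If $\ell,\ell'\in\cT$ have no common leg, the corresponding variables are independent given $\cF_s$. The same argument, with the second bound of the lemma, shows that both are selected with probability $P_\ell P_{\ell'}(1+O(\e^{9\kappa}))$. If they have a common leg and $\ell'\ne\pm\ell$, this probability is $\lesssim\varpi^2$.

Let $\mathcal X$ be the number of selected targets. By Lemma \ref{targets} we obtain $\mathbb E\mathcal X\gtrsim N^{n-3}\varpi$ and
\[
\mathrm{Var}\,\mathcal X/(\mathbb E\mathcal X)^2\lesssim\e^{9\kappa}+\e^{-\sigma}N^{-1}+1/\mathbb E\mathcal X .
\]
We conclude by \eqref{scales} and Chebyshev's inequality.
\end{proof}

\subsection{An isolated resonance}
On $\cG_S$ we define the $\cF_S$-measurable quantities
\[
y_j^*:=R_j\min\Big\{1,\ \e^{-2\kappa}B\sum_{g\in F[j]}\fs(g)\Big\},\qquad k_j:=\partial_{y_j}(\und F+\und{\tilde Z})(a,y^*).
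\]
The vector $y^*$ will bound the excursion of the actions. By \eqref{fin}, $\sum y_j^*/R_j\le m$.

\begin{prop}\label{isol}
For all $V$ outside a set of measure $O(\e^c)$, with $c>0$, one has $V\in\cG_S$ and there is a target $\ell$ such that:
\begin{enumerate}
\item[(i)] $g_{\pm\ell}\in F$, and $\omega(V)\cdot\ell$ is within $o(\varpi)$ of $U_\ell$;
\item[(ii)] for every leg $j$ of $\ell$, one has $k_j\le\e^\kappa w$ and $\sum_{g\in F[j]\setminus\{g_{\pm\ell}\}}W(g)\lesssim\e^\kappa w^2$.
\end{enumerate}
\end{prop}

\begin{proof}
We work on $\cG_S$. Call $\ell\in\cL$ \emph{alive} if $g_\ell\in F_S^{\rm or}$. This is an $\cF_S$-event, and it implies $|X_S\cdot\ell|\le2\lambda_S$. By \eqref{shift}, a selected target satisfies $|\bar\omega_s\cdot\ell|\lesssim\rho_s$ for all $s\le S$, so it is alive. It also satisfies (i), because $|\omega(V)-X_{S'}|_\infty\lesssim\rho_{S'}\lesssim\e^\kappa w$. By Lemma \ref{prob} it is enough to show that, with the required probability, every selected target satisfies (ii).

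\emph{Original terms.} Let $W^0$ denote the norm $W$ in the initial frame, so that $W\lesssim W^0$. Let $\mathcal Y$ be the sum of $\min\{1,W^0(g_{\ell'})/w^2\}$ over all the pairs of alive, linearly independent harmonics $\ell\in\cT$, $\ell'\in\cL$ with a common leg. We use Lemmas \ref{targets} and \ref{prob}, the bound \eqref{mu0}, and $\min\{1,W^0/w^2\}\le\mu/w$. They give
\[
\mathbb E\mathcal Y\lesssim\lambda_S^2\,\e^{-\sigma}N^{n-4}\,\frac{\mu(F_0)}w\lesssim\e^{-\kappa}\frac{B^2}N\lesssim\e^{1/2}.
\]
So $\mathcal Y\le\e^\kappa$ outside an $\cF_S$-event of probability $O(\e^{1/4})$. Assume that this bound holds. The multiples $h\ell$ with $|h|\ge2$ have $W\lesssim\varpi^4$. Hence the original terms contribute $O(\e^\kappa w^2)$ to the sum in (ii), for every alive target.

By Proposition \ref{bnf}, every target has $W^0(g_\ell)\gtrsim\varpi^2\gg\e^\kappa w^2$. So the bound on $\mathcal Y$ also shows that two alive targets $\ell'\ne\pm\ell$ have no common leg.

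\emph{Heavy modes.} Let $h_j$ be the sum of $\min\{1,W(g)/w^2\}$ over $g\in F[j]\cap F_S^{\rm sec}$. Call the mode $j$ \emph{heavy} if $h_j>\e^\kappa$ or $k_j>\e^\kappa w$. By \eqref{fin}, $\sum_jh_j\lesssim\e^{11\kappa}B$. By Lemma \ref{norms}(vi), the sum of the $k_j$ over any $m$ modes is $\lesssim\e^{10\kappa}Bw$. Since $m\ge B$, there are $\lesssim\e^{9\kappa}B$ heavy modes.

Each mode is a leg of at most two alive targets. So only $O(\e^{9\kappa}B)$ alive targets have a heavy leg, and they form an $\cF_S$-measurable set. By Lemma \ref{prob}, each of them is selected with conditional probability $\lesssim\varpi/\rho\lesssim1/B$. Thus, outside a set of measure $O(\e^{9\kappa})$, no selected target has a heavy leg. This gives (ii).
\end{proof}

\section{Proof of Theorems \ref{break} and \ref{stab}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $V\in\cG_S$ and $t\le1/\rho$. Note that $1/\rho\ge\e^{-\tau+\eta}$. By \eqref{rough}, $\sum_j|J_j(t)|/R_j\lesssim\e^{14\kappa}$, so $z(t)$ remains in $\cD(1/40)$. Moreover $\theta_j(t)=\theta_j(0)+\omega_jt+O(\e^{10\kappa})$. The theorem follows from \eqref{close} and Lemma \ref{red}.
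\end{proof}

\begin{proof}[Proof of Theorem \ref{break}]
No solution of $x''=\pm\sin x$ with $x'(0)\in[1/2,1]$ is affine on $[0,1]$. By compactness there is an absolute constant $\delta_0>0$ such that all these solutions satisfy
\begin{equation}\label{pend}
\max_{0\le s\le1}|x(s)-x(0)-bs|\ge\delta_0\qquad\forall b\in\R .
\end{equation}
Set $\delta:=\min\{10^{-3},\delta_0/(8n)\}$. Let $V$ and $\ell$ be as in Proposition \ref{isol}, and let $T:=1/\varpi_\ell\le\e^{-\kappa}/w\le\e^{-\tau-\eta}$.

Assume by contradiction that $\Delta(T)\le\delta$. By \eqref{close} there is $\nu$ such that, as long as $t\le T$ and $z(t)\in\cD(1/40)$,
\begin{equation}\label{hyp}
|J_j(t)|\le5\delta a_j^2,\qquad|\theta_j(t)-\theta_j(0)-\nu_jt|\le3\delta,\qquad|j|\le K .
\end{equation}

\emph{First step (the orbit stays in the domain).} By \eqref{rough}, $\sum_j|J_j|/R_j\lesssim\e^{14\kappa}\rho T=o(m)$. If $R_j=a_j^2$, then $|J_j|\le R_j/200$ by \eqref{hyp}.

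Suppose now that $R_j=\rho$. On a time interval of length $\e^{-5\kappa}/\rho$, the variation of $J_j$ is $O(\e^{5\kappa}\rho)$, by \eqref{rough}. On the same interval the mean of $\dot\theta_j$ is $\nu_j+O(\e^{5\kappa}\rho)$, by \eqref{hyp}. Therefore
\[
\omega_j+f_1J_j(t)=\nu_j+O(\e^{5\kappa}\rho)
\]
at all the times considered. We compare with $t=0$ and use $f_1\ne0$, to get $|J_j(t)|\lesssim\e^{5\kappa}R_j$. If the time interval under consideration is shorter than $\e^{-5\kappa}/\rho$, the bound on the variation of $J_j$ gives this directly.

In conclusion $z(t)\in\cD(1/40)$ for all $t\le T$. Integrating the second estimate in \eqref{rough}, we also get
\begin{equation}\label{dom}
|J_j(t)|\le y_j^*+y_j',\qquad\text{with}\quad y_j'\geq0,\quad\sum_jy_j'\lesssim\rho w .
\end{equation}

\emph{Second step (the equations of the resonant modes).} Let $j$ be a leg of $\ell$, and let $\psi:=\ell\cdot\theta$. In $\partial_{I_j}(\tilde Z+F)$, the derivative falls either on a polynomial in $J$ or on a monomial $u^{\ell'}$.

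The first contribution is $\lesssim k_j+\rho w\lesssim\e^\kappa w$, by \eqref{dom}, Lemma \ref{norms}(vi) and Proposition \ref{isol}. The second one is $\lesssim a_j^{-2}\sum_{F[j]}W(g)\lesssim w^2/a_N^2\lesssim\e^\kappa w$, since $n\ge8$. So \eqref{eq} gives
\[
\dot\theta_j=\omega_j+f_1J_j+o(\varpi).
\]
By Proposition \ref{bnf}, $\varphi_\ell(I)=c_n+o(1)$. Since $\rho=o(a_N^2)$, we also have $I_k=(1+o(1))|u_k^0|^2$ for all the legs $k$ of $\ell$. By Proposition \ref{isol}(ii), only the terms $g_{\pm\ell}$ matter in the equation for $J_j$:
\[
\dot J_j=2\ell_jc_n\prod_{\ell_k\ne0}|u_k^0|\,\sin\psi+o(\varpi^2).
\]

\emph{Third step (the pendulum).} Set $y:=(\omega\cdot\ell+f_1\ell\cdot J)/\varpi_\ell$, and use the time $s=\varpi_\ell t\in[0,1]$. Since $\sum\ell_j^2=n$, the definition of $\varpi_\ell$ gives
\[
\psi'=y+o(1),\qquad y'=\pm\sin\psi+o(1),
\]
and $y(0)$ is within $o(1)$ of $[1/2,1]$. By Gronwall's lemma, $\psi$ is uniformly within $o(1)$ of one of the solutions in \eqref{pend}. On the other hand, by \eqref{hyp}, $\psi(s)-\psi(0)$ stays within $3n\delta<\delta_0/2$ of a linear function. This is a contradiction.
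\end{proof}

\appendix
\section{Technicalities}

\begin{proof}[Proof of Lemma \ref{norms}]
We begin with a general remark. Let $P$ be a polynomial with non negative coefficients and bounded degree $r$. Then
\begin{equation}\label{conv}
P(y)\lesssim\max_\xi P(\xi)\qquad\text{whenever}\quad0\le y_j\lesssim1,\quad\sum y_j\lesssim m .
\end{equation}
To see this we may assume, by scaling, that $y_j\le1$ and $\sum y_j\le m$. Then $y$ is the mean of a random $\xi$. Taking $r$ independent copies, we get $P(y)\le\mathbb EP(\xi^1+\dots+\xi^r)\lesssim\max P(1_\cJ)$, where $\#\cJ\le rm$. Finally, a random subset of $\cJ$ with $\min\{m,\#\cJ\}$ elements contains any $r$ given indices with probability $\gtrsim1$. This proves \eqref{conv}.

For such polynomials, a directional derivative along a non negative vector is bounded by the corresponding increment. This and \eqref{conv} give (vi) and the second part of (v). The first part of (v) is clear.

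For (iii), note that each power of $\sqrt\rho$ replaces a factor $b_j^\alpha\ge\alpha$, and each power of $\rho$ coming from $y$ replaces a factor $R_j^\alpha\ge\min\{\rho,\alpha^2\}$. Hence $\cN^{\rm lo}(g)\lesssim W(g)\max\{1,\sqrt\rho/\alpha\}^3$, which is (iii).

Let $g=u^\ell\varphi$ and $g'=u^{\ell'}\varphi'$. Then
\[
\{g,g'\}=\im\,u^\ell u^{\ell'}\Big(\varphi'\,\ell'\cdot\nabla\varphi-\varphi\,\ell\cdot\nabla\varphi'+\varphi\varphi'\sum_j\frac{\ell'_j|\ell_j|-\ell_j|\ell_j'|}{2I_j}\Big).
\]
The product $u^\ell u^{\ell'}$ equals $u^{\ell+\ell'}$ times a monomial in $I=I^c+J$. This monomial contains $I_j$ whenever $\ell_j\ell'_j<0$, which is the only case in which the last summand is not zero. Therefore, if $a_j^2+y_j\lesssim x_j^2$ for all $j$,
\begin{equation}\label{maj}
\und{\{g,g'\}}\lesssim\sum_j\Big(\partial_{x_j}\und g\,\partial_{x_j}\und g'+x_j\partial_{x_j}\und g\,\partial_{y_j}\und g'+x_j\partial_{x_j}\und g'\,\partial_{y_j}\und g\Big).
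\end{equation}
The same inequality holds after applying $\fd$ to both sides.

We prove (i) and (iv). Let $0\le\alpha\le\alpha'$, and evaluate at $(b^\alpha,R^\alpha\xi)$. We claim that
\begin{equation}\label{key}
\partial_{y_j}\und g'\lesssim\rho\,\fs(g')\quad\text{for all }j,\qquad\quad\und g'\lesssim\rho\,\fs(g')R_j^\alpha\quad\text{if }\ell_j'\ne0 .
\end{equation}
By monotonicity and \eqref{conv}, $\partial_{y_j}\und g'\lesssim W(g')/R_j^{\alpha'}$. This gives the first bound. The second one is obvious if $R^\alpha_j=\rho$. Otherwise, by momentum conservation, $\ell'$ has another leg $k$ with $\jap k\gtrsim\jap j$. Then
\[
\und g'/(b^\alpha_j)^2\lesssim\und g'/(b^\alpha_jb^\alpha_k)\le W(g')/\alpha'^2 ,
\]
and \eqref{key} is proved. Only the boundedly many legs of $\ell$ and $\ell'$ contribute to \eqref{maj}, and $\partial_{y_j}\und g\lesssim W(g)/R_j^\alpha$. So \eqref{key} gives (i). On $\cD(1/10)$ we have $|u_j|\asymp a_j$. Hence \eqref{key} with $\alpha=0$, together with \eqref{conv}, gives (iv).

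We prove (ii). Sum \eqref{maj} over the two lists, and evaluate at $(a+\sqrt\rho\,\xi,\rho\xi)$. Write $\mathsf D=1+\sqrt\rho\,\fd$, so that $\mathsf D(PP')\le\mathsf DP\,\mathsf DP'$. By \eqref{conv} and Euler's identity,
\[
\sup_j\mathsf D\partial_{x_j}\und F\lesssim\frac{\cN(F)}{\sqrt\rho},\qquad\fd\und F\le\frac{\cN(F)}{\sqrt\rho},\qquad\sup_j\mathsf D\partial_{y_j}\und F\lesssim\frac{\cN(F)}\rho,\qquad\sum_j\mathsf D(x_j\partial_{x_j}\und F)\lesssim\cN(F),
\]
and likewise for $G$. The last two bounds control the last two summands of \eqref{maj}. For the first summand we use
\[
\mathsf D\sum_j\partial_{x_j}\und F\,\partial_{x_j}\und G\le\fd\und F\,\sup_j\mathsf D\partial_{x_j}\und G+\fd\und G\,\sup_j\mathsf D\partial_{x_j}\und F .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{bnf}]
Call a homogeneous polynomial \emph{bounded} if its monomials have zero mass and momentum, and its coefficients are bounded uniformly in $M$ and $V$. If the degree is $r$, the vector field is majorized by an $(r-1)$-fold convolution. So it is $O(|u|_p^{r-1})$ in $\tw_p$, and its differential is $O(|u|_p^{r-2})$ on $\ell^1$. The bracket of two bounded polynomials is bounded, because the contracted index is determined by the momentum.

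For $r=4,6,\dots,D$, consider the monomials of degree $r$ of the current Hamiltonian whose harmonic satisfies $\ell\ne0$ and $|\cE(\ell)|\ge|\ell|/2$. Their divisors satisfy $|\cE(\ell)+V\cdot\ell|\ge|\cE(\ell)|/4$. They are therefore removed by the time one flow of a bounded polynomial $G_r$, and $\cB$ is the composition of these flows. The bracket of $G_r$ with the quadratic part is a bounded polynomial. Hence the nonlinear part of the vector field remains holomorphic on a ball of $\tw_p$, with uniform bounds. The estimate on $\mathcal R$ is then a Cauchy estimate.

There are no harmonics with $|\ell|=2$. Those with $|\ell|=4$ have $|\cE(\ell)|\ge2$, by the identity in the proof of Lemma \ref{triple}, so they are removed. The quartic terms of $H$ with zero harmonic add up to $\frac{f_1}2\sum I_j^2$.

If $\ell$ has $n$ distinct legs, the coefficient of $u^\ell$ in $H$ is $c_n$. Its correction is a bounded sum of iterated brackets. Each of them involves at least two bounded polynomials of degree $\ge4$, and all of these but one are among the $G_r$. The contractions in an iterated bracket form a tree. This tree has at least two leaves, so one leaf is a monomial of some $G_r$. Such a monomial consists of a set $\cJ$ of legs of $\ell$ and of one contracted index. Its value of $|\cE|$ is the left hand side of \eqref{generic}, and so its coefficient is $O(1/\Lambda)$.
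\end{proof}

\begin{proof}[Proof of Lemma \ref{expo}]
If $p\ge2$ take $q=q_0=1/2+1/\tau$. Then $\Sigma\lesssim\e^q$, and both bounds are immediate.

Let $p<2$, and set $q_0:=\min\{1/p,\,1/2+1/\tau\}$. We shall choose $q\le1/p$, so that $\Sigma\lesssim L\alpha^q\log(2L)$. Write $\alpha=\e^A$, with $A\ge1$. It is enough to find $q\in[q_0,1/p]$ such that
\begin{align*}
P_1(q)&:=(n-3)(A-1)-pq(n-2)A\le-pc_*,\\
P_2(q)&:=(n-3)(A-1)-pq(nA-2\tau)-p\tau\le0 .
\end{align*}
The definition \eqref{tau} says that
\begin{equation}\label{en}
e_n:=n-3+6\tau/n-(2-p)\tau\ge0\qquad\text{for all even }n\ge6 .
\end{equation}
With $A_n:=2\tau/n$, one has the identity
\[
P_2(q)=-e_n+(A-A_n)(n-3-pqn).
\]

\emph{Case 1: $A\ge A_n$.} Take $q=1/p$. Then $P_2=-e_n-3(A-A_n)\le0$ and $P_1=-A-(n-3)\le-4$.

We are left with $1\le A<A_n$, which involves finitely many values of $n$. The function $P_2(q_0)$ is affine in $A$. It equals $-e_n\le0$ at $A=A_n$, and it equals $p((2q_0-1)\tau-q_0n)\le0$ at $A=1$. So $P_2(q_0)\le0$ in this range. Since $P_1$ decreases with $q$, it suffices to find a suitable $q\le1/p$, and then to replace it by $\max\{q,q_0\}$.

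\emph{Case 2: $A<A_n$ and $n^2>4\tau$.} Take $pq=(n-3)/n$. Then $P_2=-e_n\le0$ and
\[
P_1=(n-3)(2A/n-1)\le(n-3)(4\tau/n^2-1)<0 .
\]

\emph{Case 3: $A<A_n$ and $n^2\le4\tau$.} Define $q'$ by $pq'=\frac{(n-3)(A-1)}{(n-2)A}\le\frac{n-3}{n-2}$. Then $P_1(q')=0$, and
\begin{align*}
P_2(q')&=-e_n+\frac{n-3}{n-2}(A_n-A)\Big(2-\frac nA\Big)\le-e_n+\frac{(2\sqrt\tau-n)^2}n\\
&=(2-p)\tau+3-4\sqrt\tau-\frac{2\tau}n\le(2-p)\tau+3-5\sqrt\tau .
\end{align*}
Now apply \eqref{en} to an even integer at distance at most $1$ from $\sqrt{6\tau}$. It gives $(2-p)\tau+3\le2\sqrt{6\tau}+1/6$. As $\tau>17$, the right hand side is smaller than $5\sqrt\tau$. Thus $P_2(q')$ is negative, uniformly in $A$, and we can take for $q$ the number $q'$ increased by a small constant.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM} M. Aizenman, S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).
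\bibitem{BG} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).
\bibitem{BCa} J. Bernier, N. Camps, \emph{Long time stability for cubic nonlinear Schr\"odinger equations on non-rectangular flat tori}, arXiv:2402.04122.
\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert, \emph{Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations}, Ann. PDE 6 (2020).
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, preprint (2024).
\bibitem{BP} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.
\bibitem{BC} L. Biasco, L. Chierchia, \emph{Singular KAM theory}, arXiv:2309.17041.
\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile, M. Procesi, \emph{Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, preprint (2024).
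\bibitem{BMP21} L. Biasco, J. E. Massetti, M. Procesi, \emph{Almost periodic invariant tori for the NLS on the circle}, Ann. Inst. H. Poincar\'e C 38 (2021).
\bibitem{BMP23} L. Biasco, J. E. Massetti, M. Procesi, \emph{Small amplitude weak almost periodic solutions for the 1d NLS}, Duke Math. J. 172 (2023); arXiv:2106.00499.
\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{B04} J. Bourgain, \emph{Recent progress on quasi-periodic lattice Schr\"odinger operators and Hamiltonian PDEs}, Russian Math. Surveys 59 (2004).
\bibitem{B05} J. Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005).
\bibitem{CW} C.-Q. Cheng, L. Wang, \emph{Destruction of Lagrangian torus for positive definite Hamiltonian systems}, Geom. Funct. Anal. 23 (2013).
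\bibitem{Ch} B. V. Chirikov, \emph{A universal instability of many-dimensional oscillator systems}, Phys. Rep. 52 (1979).
\bibitem{Co} H. Cong, \emph{The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation}, Math. Ann. 390 (2024).
\bibitem{FG} E. Faou, B. Gr\'ebert, \emph{A Nekhoroshev-type theorem for the nonlinear Schr\"odinger equation on the torus}, Anal. PDE 6 (2013).
\bibitem{K} S. B. Kuksin, \emph{Fifteen years of KAM for PDE}, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).
\bibitem{Ma} J. N. Mather, \emph{Destruction of invariant circles}, Ergodic Theory Dynam. Systems 8 (1988).
\bibitem{TL} Z. Tong, Y. Li, \emph{Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations}, arXiv:2610.22072.
\end{thebibliography}

\end{document}
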